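\documentclass[a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mob}{\mathbf m}
\newcommand{\mass}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}[proposition]{Remark}

\title[The no-slip paradox for thin film equations]
{The no-slip paradox for thin film equations as a consequence of their weighted-Wasserstein structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  It is a long-standing conjecture that solutions of the thin film equation $u_t+(u^nu_{xxx})_x=0$
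  have constant support if $n\ge3$.
  This was known for $n\ge4$, which leaves out the exponent $n=3$ given by the no-slip condition.
  We prove the conjecture for every $n\ge3$ and every weak solution with bounded energy and finite dissipation.
  The same holds for radial solutions in any dimension and in the presence of external forces.
  No contact angle, entropy inequality or regularity of the free boundary is assumed, and the range of $n$ is optimal.
  The proof uses only the gradient flow geometry of the equation:
  the support is constant along every curve of bounded Dirichlet energy
  whose speed and energy slope, both measured in the transport metric with mobility $u^n$, are square integrable in time.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}
We study the support of non-negative solutions to the degenerate fourth order equation
\begin{equation}\label{eq.tfe}
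  \partial_tu+\dv\big(\mob(u)(\nabla\Delta u+f)\big)=0\qquad\text{in }(0,T)\times\OO,
\end{equation}
with no flux through the boundary of $\OO\subset\R^d$.
The unknown $u$ is the height of a viscous film that moves on a solid under surface tension and a further force $f$.
The \emph{mobility} $\mob(s)$ behaves like $s^n$ for small $s$.
The model case is
\begin{equation}\label{eq.model}
  u_t+(u^nu_{xxx})_x=0
\end{equation}
on an interval.
The exponent encodes the boundary condition between liquid and solid.
No slip gives $n=3$, while Navier slip gives $n=2$.

Huh and Scriven \cite{HS} and Dussan V.\ and Davis \cite{DD} found that the no-slip condition
makes the flow near a moving contact line singular, with an infinite rate of dissipation.
For \eqref{eq.model}, this \emph{no-slip paradox} is seen from a short calculation.
A profile that travels with speed $c$ dissipates energy at the rate $c^2\int u^{2-n}\dd x$,
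and for a wedge this integral diverges exactly if $n\ge3$.
One therefore expects that
\begin{center}
  \emph{for $n\ge3$, the support of a solution to \eqref{eq.model} does not change in time.}
\end{center}

This statement has been a conjecture since the theory of weak solutions was developed in the 1990s;
see \cite{BBD} and the introductions of \cite{Fischer,DNF}.
Bernis and Friedman \cite{BF} constructed non-negative weak solutions and showed that their support does not shrink if $n\ge4$.
Beretta, Bertsch and Dal Passo \cite{BBD} extended this to $n\ge3/2$, for solutions obtained from positive approximations,
and proved that the support is constant if $n\ge4$.
For $0<n<3$, on the other hand, there are solutions that spread with finite speed \cite{Bernis1,Bernis2}
and wet a bounded interval completely in finite time \cite{BBD,BP}.

For $3\le n<4$, the evidence has been of two kinds.
First, there are neither self-similar source-type solutions \cite{BPW} nor advancing travelling fronts \cite{BKO}.
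Second, spreading slows down logarithmically when a small slip length is added to the model with $n=3$ and sent to zero.
Giacomelli and Otto \cite{GO} proved this for the size of the apparent support of a droplet in an intermediate time regime;
see \cite{GGO,DM} for related results on Tanner's law, and \cite{GLN} for recent work in which shear thinning takes the place of slip.
To our knowledge, the conjecture itself has been open for every $n\in[3,4)$.

We prove it here, building on the approach of Lisini, Matthes and Savar\'e \cite{LMS}.
They treat equations like \eqref{eq.tfe} as gradient flows of the Dirichlet energy
in the weighted-Wasserstein metrics of \cite{DNS},
and they obtain non-negativity and conservation of mass from the geometry.
In one dimension, the squared length of a tangent vector $u_t=-J_x$
and the squared slope of the energy $\frac12\int u_x^2\dd x$ are formally
\begin{equation}\label{eq.tensor}
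  \int\frac{J^2}{\mob(u)}\dd x\qquad\text{and}\qquad\int_{\{u>0\}}\mob(u)\,u_{xxx}^2\dd x.
\end{equation}
Along a solution of \eqref{eq.model}, both equal the dissipation.
The theorems of \cite{DNS,LMS} need a concave mobility, so they do not apply to $s^n$ with $n\ge3$.
The two quantities in \eqref{eq.tensor}, however, make sense along any given curve.
We show that their integrability in time is enough to pin the support.

\subsection{Hypotheses}
Let $\Omega\subset\R$ be an open interval, bounded or not.
In order to include radial solutions, we fix a positive coefficient $a\in C^\infty(\Omega)$ and write
\[
  Lu:=(a\,u_x)_x .
\]
For \eqref{eq.model} one takes $a\equiv1$.

\begin{definition}\label{def.adm}
  A continuous function $u:[0,T]\times\Omega\to[0,\infty)$ is an \emph{$n$-admissible curve}
  if $u(t)$ has the same mass $\mass\in(0,\infty)$ for all $t$, and if the following holds.
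  There is a locally integrable flux $J$, vanishing on $\{u=0\}$, such that
  \begin{equation}\label{C}\tag{C}
    \int_0^T\!\!\int_\Omega(u\zeta_t+J\zeta_x)\dd x\dd t=0
  \end{equation}
  for all smooth $\zeta$ that vanish near $t=0$ and $t=T$ and for which $\zeta_x$ has compact support.
  For a.e.\ $t$, the function $u(t)$ belongs to $H^3_{\rm loc}(\{u(t)>0\})$.
  For every compact interval $K\subset\Omega$,
  \begin{gather}
    \label{E}\tag{E}
    \sup_{t\in[0,T]}\int_Ku_x^2\dd x<\infty,\\
    \label{D}\tag{D}
    \int_0^T\!\!\int_{K\cap\{u(t)>0\}}\Big(\frac{J^2}{u^n}+u^n\,|(Lu)_x|^2\Big)\dd x\dd t<\infty.
  \end{gather}
\end{definition}

No relation between $J$ and $(Lu)_x$ is required.
In the language of \cite{AGS}, condition \eqref{D} says that the speed and slope terms
in De Giorgi's formulation of the gradient flow are finite.

For equation \eqref{eq.tfe}, we assume that $\mob$ is continuous on $[0,\infty)$ and that
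\begin{equation}\label{M}\tag{M}
  0<\inf_{0<s\le R}\frac{\mob(s)}{s^n}\le\sup_{0<s\le R}\frac{\mob(s)}{s^n}<\infty\qquad\text{for every }R>0.
\end{equation}

\subsection{The pinning result for admissible curves}
Supports are always taken relative to the spatial domain.

\begin{theorem}\label{thm.main}
  Let $n\ge3$, and let $u$ be an $n$-admissible curve. Then
  \[
    \supp u(t)=\supp u(0)\qquad\text{for all }t\in[0,T].
  \]
\end{theorem}

\subsection{The pinning result for thin film equations}
We consider two settings.
If $d=1$, then $\OO=\OO'$ is any open interval.
If $d\ge2$, then $\OO$ is $\R^d$ or a ball centered at the origin, $\OO':=\OO\setminus\{0\}$, and $u(t)$ is radial for all $t$.
In both settings, a function
\begin{equation}\label{eq.class}
  u\in C([0,T];L^1(\OO))\cap L^\infty(0,T;H^1(\OO))
\end{equation}
has a continuous representative on $[0,T]\times\OO'$,
since it is locally $1/2$-H\"older continuous on $\OO'$, uniformly in time.
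The set $\{u>0\}\subset[0,T]\times\OO'$ refers to this representative.

\begin{definition}\label{def.weak}
  A function $u\ge0$ with \eqref{eq.class} is a \emph{weak solution of \eqref{eq.tfe} with finite dissipation}
  if $u(t)\in H^3_{\rm loc}(\{u(t)>0\})$ for a.e.\ $t$,
  \begin{equation}\label{eq.finite}
    \iint_{\{u>0\}}\mob(u)\big(|\nabla\Delta u|^2+|f|^2\big)<\infty,
  \end{equation}
  and
  \begin{equation}\label{eq.weak}
    \int_0^T\!\!\int_\OO u\,\partial_t\zeta+\iint_{\{u>0\}}\mob(u)(\nabla\Delta u+f)\cdot\nabla\zeta=0
  \end{equation}
  for all smooth $\zeta$ that vanish near $t=0$ and $t=T$ and for which $\nabla\zeta$ has compact support in $(0,T)\times\OO'$.
\end{definition}

\begin{theorem}\label{thm.main2}
  Assume \eqref{M} with $n\ge3$.
  Let $u$ be a weak solution of \eqref{eq.tfe} with finite dissipation, radial if $d\ge2$.
  Then $\supp u(t)=\supp u(0)$ for all $t\in[0,T]$.
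\end{theorem}

\begin{remark}\upshape
  The scope of Theorem \ref{thm.main2} is as follows.
  \begin{itemize}
  \item The non-negative solutions of \eqref{eq.model} constructed in \cite{BF,BBD} from $H^1$ data satisfy Definition~\ref{def.weak}.
    The theorem thus proves the conjecture for them.
    It does not depend on how a solution was constructed.
  \item The statement is false for every $0<n<3$, because of the spreading solutions of \cite{BBD,BP}.
  \item The support may have infinitely many components.
    Contact lines can neither advance nor recede, and dry holes can neither open nor close.
  \item The force may depend on $u$.
    On a bounded interval, $f=-G''(u)u_x-V_x$ is allowed if $V$ is Lipschitz and $\sqrt\mob\,G''$ is bounded on bounded sets.
    This includes gravity, so a drop without slip does not slide down an inclined plane.
  \item We make no claim about zeros of $u(t)$ inside its support, or about non-radial solutions in dimension $d\ge2$.
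  \end{itemize}
\end{remark}

Common regularizations of the model add a slip term, as in $\mob_j(s)=s^3+s^2/j$,
or a precursor film, as in $u_j(0)=u_0+1/j$.
All such regularizations lose their effect in the limit.

\begin{corollary}\label{cor.slip}
  Let $\OO$ be a bounded interval, and assume \eqref{M} with $n\ge3$.
  Let $\mob_j\ge0$ be continuous functions that converge to $\mob$ locally uniformly on $[0,\infty)$.
  Let $u_j$ be weak solutions of \eqref{eq.tfe} with mobility $\mob_j$ and $f=0$, such that $u_j(0)\to u_0$ uniformly and
  \[
    \sup_j\Big(\sup_{t\in[0,T]}\int_\OO|\partial_xu_j|^2\dd x+\iint_{\{u_j>0\}}\mob_j(u_j)|\partial_x^3u_j|^2\Big)<\infty.
  \]
  Then $u_j\to0$ uniformly on $[0,T]\times(\OO\setminus\supp u_0)$.
\end{corollary}

\subsection{Key ideas of the proof}
This subsection is informal, and we take $a\equiv1$.
The rate of change of a functional along a curve is at most the speed of the curve times the slope of the functional.
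We therefore look for functionals that approximate the position of a contact line and have a controlled slope.

The obvious candidate is a smoothed version of the length of $\{u>b\}$, for a small height $b$.
Its squared slope is at most $Cb^{n-4}\int_{\{u<2b\}}u_x^2\dd x$, which tends to zero if $n\ge4$.
For $n<4$, bounds on speed and energy cannot be sufficient,
since a front $(ct-x)_+^\gamma$ with $1/2<\gamma<1/(n-2)$ locally has finite speed and finite energy.
The slope of the energy must be used as well.
But that slope vanishes on every union of parabolic droplets, however many and however steep they are.
It gives no bound on $u_x$ and no bound on the number of contact points.

We avoid counting contact points by using the cumulative mass $M(x)$ to the left of $x$.
If $M=\mu$ on a dry interval, then the function
\[
  W(x)=x+\frac{\mu-M(x)}b
\]
has a local minimum near the left end of that interval.
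The minimal value tends to the position of the contact line as $b\downarrow0$.
Up to a constant, each $W(x)$ is a potential energy $\int Vu$ whose potential $V$ is a step function, so its slope is infinite.

Potential energies are also too singular for direct use in \cite{LMS}, where they fail to be geodesically semi-convex.
The remedy there is to combine them with the entropy whose density satisfies $U''=1/\mob$.
We use the same pair of objects, but combine them differently.
With $U(s)\approx s^{2-n}$, we replace $\min W$ by
\[
  Y=\sup_{\xi\in\R}\Big(\xi-\frac12\int(\xi-W)_+^2\,U(u)^2\dd x\Big).
\]
The entropy keeps the optimal cut-off $(\xi-W)_+$ away from the zeros of $u$, so small droplets ahead of the front are not seen.
Our main estimate bounds the slope of $Y$ by a constant times one plus the slope of the energy, \emph{uniformly in $b$}.
Moreover, $Y$ only feels the flux in a region that carries a mass of order $b$.
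The contribution of this region to \eqref{D} vanishes as $b\downarrow0$, and hence so does the variation of $Y$.

\medskip
Section \ref{sct.prelims} introduces the functional $Y$, and Section \ref{sct.apriori} estimates its slope.
Theorem \ref{thm.main} is proven in Section \ref{sct.proof1}.
Theorem \ref{thm.main2} and Corollary \ref{cor.slip} are deduced in Section \ref{sct.proof2}.
The Appendix contains a chain rule.

\section{Preliminaries}\label{sct.prelims}

\subsection{Basic assumptions}\label{subsec.basic}
In Sections \ref{sct.prelims}--\ref{sct.proof1}, $u$ is an $n$-admissible curve and
\[
  k:=n-2\ge1 .
\]
Admissibility is preserved under restriction to a shorter time interval, under time reversal,
under the reflection $x\mapsto-x$ (applied also to $\Omega$ and $a$),
and under multiplication of $u$ and $J$ by a positive constant.

Define
\[
  M(t,x):=\int_{\Omega\cap(-\infty,x)}u(t,y)\dd y .
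\]
Since $u$ is continuous and has constant mass, Scheff\'e's lemma gives $u\in C([0,T];L^1(\Omega))$.
Thus $M$ is continuous.
By Dini's theorem, it tends to $0$ at the left end of $\Omega$ and to $\mass$ at the right end, uniformly in $t$.
Choosing $\zeta(t,x)=\int_x^\infty\phi(t,y)\dd y$ in \eqref{C}, with $\phi\in C_c^\infty((0,T)\times\Omega)$, we find
\begin{equation}\label{eq.M}
  M_x=u,\qquad M_t=-J .
\end{equation}

We fix a compact interval $K_0\subset\Omega$, to be specified in Section \ref{sct.proof1},
and $\delta_0>0$ such that $K:=K_0+[-\delta_0,\delta_0]\subset\Omega$.
After multiplying $u$ by a constant, we have for some $E\ge1$ and all $t$
\begin{equation}\label{eq.norm}
  0\le u\le1\quad\text{on }K,\qquad\int_Ku_x^2\dd x\le E .
\end{equation}
In particular, $J\in L^2((0,T)\times K)$ by \eqref{D}. We write
\[
  D(t):=\int_{K\cap\{u(t)>0\}}u^n|(Lu)_x|^2\dd x,\qquad\text{so that }D\in L^1(0,T).
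\]
Positive constants $c$ and $C$ depend only on $n$, $a$, $K_0$, $\delta_0$ and $E$.
Constants $C_b\ge1$ may also depend on the parameter $b$ introduced next.
No constant depends on the parameter $\eps$.

\subsection{The potential and the entropy}
Given $\mu\in[0,\mass]$, $b\in(0,1)$ and $\eps\in(0,b/4]$, set
\[
  W(t,x):=x+\frac{\mu-M(t,x)}b,\qquad U(s):=s^{-k}\Big(1+\frac\eps s\Big).
\]
We use the conventions $U(0)=\infty$ and $0\cdot\infty=0$. By \eqref{eq.M},
\begin{equation}\label{eq.W}
  W_x=1-\frac ub\le1,\qquad W_t=\frac Jb .
\end{equation}
Up to a factor, $s^{-k}$ is the entropy density of the mobility $s^n$.
The additional, more singular term enforces positivity, as it does in the regularization of \cite{BF}.
The function $U$ is strictly decreasing, and for all $s>0$
\begin{equation}\label{eq.U}
  2U(2s)\le U(s)\le2^{k+1}U(2s),\qquad s|U'(s)|+s^2|U''(s)|\le CU(s).
\end{equation}
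Since $k\ge1$, we also have
\begin{equation}\label{eq.Ulow}
  U(s)\ge s^{-1},\qquad U(s)\ge\eps s^{-2},\qquad U(s)^3\ge s^{-n}\qquad\text{for }0<s\le1.
\end{equation}

\subsection{The regularized position of a contact line}
For a compact interval $I\subset K_0$, define
\begin{equation}\label{eq.Y}
  S(t,\xi):=\frac12\int_I\big(\xi-W(t,x)\big)_+^2\,U(u(t,x))^2\dd x,\qquad
  Y_I^-(t):=\sup_{\xi\in\R}\big(\xi-S(t,\xi)\big).
\end{equation}
The function $S(t,\cdot)$ is convex, with values in $[0,\infty]$. Let $w(t):=\min_IW(t,\cdot)$.
We call $I$ a \emph{valley at time $t$} if
\[
  W(t,\cdot)\ge w(t)+2b\quad\text{at both end points of }I.
\]

\begin{lemma}\label{lem.opt}
  Let $I$ be a valley at time $t$.
  Then the supremum in \eqref{eq.Y} is attained at a unique point $\xi_*(t)$, and
  \begin{equation}\label{eq.Yw}
    w(t)\le Y_I^-(t)\le\xi_*(t)<w(t)+2b .
  \end{equation}
  The compact set $\{x\in I:W(t,x)\le\xi_*(t)\}$ contains no zero of $u(t)$ and no end point of $I$.
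  The function $z:=(\xi_*(t)-W(t,\cdot))_+$ on $I$ satisfies
  \begin{equation}\label{eq.z}
    \int_Iz\,U(u)^2\dd x=1,\qquad z\le2b^k,\qquad\int_{I\cap\{u>2b\}}z\dd x\le b^{2k}.
  \end{equation}
  If $I$ is a valley for all $t\in[t',t'']$, then $\xi_*$ is continuous on $[t',t'']$.
\end{lemma}

\begin{proof}
  We omit $t$ from the notation.
  Let $\xi_0$ be the minimum of $W$ over the zeros of $u$ in $I$, with $\xi_0=\infty$ if there are none, and put
  \[
    Q(\xi):=\int_I(\xi-W)_+U(u)^2\dd x .
  \]
  On $(-\infty,\xi_0)$, the function $Q$ is finite and continuous, and $Q=\partial_\xi S$.
  It vanishes for $\xi\le w$ and is strictly increasing on $(w,\xi_0)$.

  For $w\le\xi\le w+2b$, the function $(\xi-W)_+$ vanishes at the right end of $I$.
  We integrate the derivative of its square from a minimum point of $W$ to that end.
  By \eqref{eq.W},
  \begin{equation}\label{eq.Qlow}
    \frac12(\xi-w)^2\le\int_I(\xi-W)_+\Big(1-\frac ub\Big)_+\dd x\le b^{2k}Q(\xi).
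  \end{equation}
  In particular, $Q(w+2b)\ge2$.

  Suppose that $\xi_0<w+2b$.
  Then $\xi_0=W(x_0)$ for a zero $x_0$ of $u$ in the interior of $I$.
  For $x<x_0$ close to $x_0$, we have $\xi_0-W(x)\ge(x_0-x)/2$ by \eqref{eq.W},
  and $u(x)^2\le E(x_0-x)$ by \eqref{eq.norm}.
  In view of \eqref{eq.Ulow}, the integrand of $Q(\xi_0)$ is at least $\eps^2/(2E^2(x_0-x))$ there.
  Hence $Q(\xi_0)=\infty$.

  In either case, monotone convergence shows that $Q(\xi)>1$ for $\xi$ slightly below $\min\{\xi_0,w+2b\}$.
  So there is exactly one $\xi_*<\min\{\xi_0,w+2b\}$ with $Q(\xi_*)=1$.
  It is the unique maximizer of the concave function $\xi-S(\xi)$.
  Since $S(w)=0$ and $S\ge0$, we obtain \eqref{eq.Yw}.
  The claim on zeros and end points follows from $\xi_*<\min\{\xi_0,w+2b\}$.

  The bound $z\le2b^k$ follows from \eqref{eq.Qlow} with $\xi=\xi_*$.
  Since $z$ vanishes at both ends of $I$, we have $\int_Iz(u/b-1)\dd x=\int_Izz_x\dd x=0$.
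  Therefore, by \eqref{eq.Qlow} again,
  \[
    \int_{I\cap\{u>2b\}}z\dd x\le\int_Iz\Big(\frac ub-1\Big)_+\dd x=\int_Iz\Big(1-\frac ub\Big)_+\dd x\le b^{2k}.
  \]

  Finally, $\xi_0$ is lower semi-continuous in $t$.
  So the set $\{(t,\xi):\xi<\xi_0(t)\}$ is relatively open, and $Q$ is jointly continuous on it.
  Continuity of $\xi_*$ now follows from the strict monotonicity of $Q$ in $\xi$.
\end{proof}

\section{A priori estimates}\label{sct.apriori}
In this section we fix a time $t$ with $u(t)\in H^3_{\rm loc}(\{u(t)>0\})$ and $D(t)<\infty$, and we omit it from the notation.
Note that $Lu$ is locally absolutely continuous on $\{u>0\}$.
We also fix a valley $I\subset K_0$, and we let $z$ be as in Lemma \ref{lem.opt}.

\subsection{A one-sided bound on the curvature}
The slope of the energy gives no lower bound on $Lu$, because of parabolic droplets.
It does give an upper bound.
In contrast to the integral inequalities used in \cite{Bernis2} for $n<3$,
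this bound needs no condition at the zeros of $u$.

\begin{lemma}\label{lem.curv}
  There is a constant $C\ge1$ such that, with $\lambda:=C(1+D)^{1/5}$,
  \[
    Lu\le\lambda^2u^{1-2k}\qquad\text{on }K_0\cap\{u>0\}.
  \]
\end{lemma}

\begin{proof}
  Let $x\in K_0$ with $h:=u(x)>0$ and $A:=Lu(x)>0$. By reflection, we may assume $u_x(x)\ge0$.
  Let $s_1\le\delta_0$ be maximal such that $u>0$ and $Lu>A/2$ on $[x,x+s_1)$.
  Two integrations give
  \[
    u(x+s)\ge h+cAs^2\qquad\text{for }0\le s\le s_1.
  \]
  If $s_1=\delta_0$, then $A\le C$, because $u\le1$.
  Otherwise $Lu(x+s_1)=A/2$, since $u(x+s_1)>0$. The Cauchy--Schwarz inequality then yields
  \[
    \frac{A^2}4\le D\int_0^\infty\frac{\mathrm ds}{(h+cAs^2)^n}\le CD\,h^{1/2-n}A^{-1/2}.
  \]
  Thus $A\le CD^{2/5}h^{-(2k+3)/5}$.
  The claim follows because $h\le1$, and $(2k+3)/5\le2k-1$ for $k\ge1$.
\end{proof}

From now on, $\lambda$ denotes the number from Lemma \ref{lem.curv}. It satisfies $\lambda\ge1$ and $D\le\lambda^5$.

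\subsection{Lower bounds on the film height}

\begin{lemma}\label{lem.rho}
  We have $z\,U(u)\le C\lambda$ on $I$.
\end{lemma}

\begin{proof}
  By Lemma \ref{lem.opt}, the function $zU(u)$ is continuous on $I$ and not identically zero.
  Let $x$ be a maximum point, let $\rho$ be the maximal value, and put $h:=u(x)$.
  If $h\ge b/2$, then $\rho\le2b^kU(b/2)\le C$ by \eqref{eq.z}.

  Assume $h<b/2$. Choose $e\in\{-1,1\}$ with $e\,u_x(x)\le0$, and set
  \[
    l:=\min\big\{z(x)/2,\ c_0h^k/\lambda\big\},
  \]
  where $c_0>0$ is a small constant.
  Let $s\le l$ be such that the segment from $x$ to $x+es$ lies in $I$ and that $u\le2h$ on it.
  On this segment $|W_x|\le1$, and so $z\ge z(x)/2$.
  In particular, the segment contains no end point of $I$.
  Maximality of $\rho$ gives $U(u)\le2U(h)\le U(h/2)$ on the segment, that is, $u\ge h/2$.
  By Lemma \ref{lem.curv}, $Lu\le C\lambda^2h^{1-2k}$ there.
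  Integrating twice and using $e\,u_x(x)\le0$, we obtain
  \[
    u(x+es)\le h+C\lambda^2h^{1-2k}s^2\le\tfrac32h,
  \]
  provided that $c_0$ is small enough.
  By continuity, the bounds $u\le2h$ and $z\ge z(x)/2$ therefore hold on the whole segment of length $l$.
  Now \eqref{eq.z} and \eqref{eq.U} imply
  \[
    1\ge c\,l\,z(x)U(h)^2\ge c\min\Big\{\rho^2,\ \frac{\rho\,h^kU(h)}\lambda\Big\}\ge c\min\Big\{\rho^2,\frac\rho\lambda\Big\}.
  \]
  Hence $\rho\le C\lambda$.
\end{proof}

The next lemma controls the extra factor $1+\eps/u$ in the entropy.
Its proof shows that a very low point of $\{z>0\}$ is joined to the height $b/2$ by a flank without zeros,
and that $u_x$ is bounded along this flank.

\begin{lemma}\label{lem.flank}
  For every $b\in(0,1)$ there is $\eps(b)\in(0,b/4]$, independent of $t$, $\mu$ and $I$, such that for $\eps=\eps(b)$
  \[
    1+\frac\eps u\le9\lambda^4\qquad\text{on }\{z>0\}.
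  \]
\end{lemma}

\begin{proof}
  Let $\eps\in(0,b/4]$ be arbitrary for the moment.
  It suffices to consider a point $x$ with $z(x)>0$ and $h:=u(x)<\eps$. Put $v(s):=u(x-s)$.

  As long as $v\le b/2$, we have $z(x-s)\ge z(x)+s/2$ by \eqref{eq.W}.
  Since $z$ vanishes at the left end of $I$, there is a first $s_*>0$ with $v(s_*)=b/2$, and $[x-s_*,x]\subset\{z>0\}$.
  In particular, $v>0$ on $[0,s_*]$. From \eqref{eq.z} and Lemma \ref{lem.rho} we get
  \begin{equation}\label{eq.flank}
    \int_0^{s_*}s\,U(v)^2\dd s\le2,\qquad s\,U(v)\le C\lambda .
  \end{equation}

  We first bound $v'$.
  Let $\psi(s):=a(x-s)v'(s)$, so that $\psi''(s)=-(Lu)_x(x-s)$.
  By \eqref{eq.Ulow} and \eqref{eq.flank},
  \begin{equation}\label{eq.psi2}
    \int_0^{s_*}s|\psi''|\dd s\le D^{1/2}\Big(\int_0^{s_*}s^2U(v)^3\dd s\Big)^{1/2}\le C\lambda^3 .
  \end{equation}
  Let $\delta:=b^2/(16E)$. By \eqref{eq.norm}, $v$ varies by at most $b/4$ on intervals of length $\delta$.
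  Hence $s_*>\delta$, and $v\ge b/4$ on $[s_*-\delta,s_*]$.
  On this interval, $\|\psi\|_{L^2}\le C$ and $\|\psi''\|_{L^2}\le C_bD^{1/2}$.
  The Sobolev embedding gives
  \[
    |\psi(s_*)|+|\psi'(s_*)|\le C_b\lambda^3 .
  \]
  Since $(\psi-s\psi')'=-s\psi''$ and $s_*\le|K_0|$, estimate \eqref{eq.psi2} shows that
  $|\psi-s\psi'|\le C_b\lambda^3$ on $[0,s_*]$. The identity
  \[
    \psi(s)=\frac s{s_*}\psi(s_*)+s\int_s^{s_*}\frac{\psi(r)-r\psi'(r)}{r^2}\dd r
  \]
  then bounds $\psi$. We conclude that
  \[
    v(s)\le h+\Theta s\quad\text{on }[0,s_*],\qquad\Theta:=C_b\lambda^3,
  \]
  with a constant $C_b\ge1$ that we now keep fixed. In particular, $s_*\ge b/(4\Theta)>h/\Theta$.

  We insert this bound into the first inequality of \eqref{eq.flank} and use \eqref{eq.Ulow}.
  On $[0,h/\Theta]$ we have $v\le2h$, and on $[h/\Theta,b/(4\Theta)]$ we have $v\le2\Theta s$.
  These two intervals give, respectively,
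  \[
    \frac{\eps^2}{32h^2\Theta^2}\le2\qquad\text{and}\qquad\frac1{4\Theta^2}\log\frac b{4h}\le2 .
  \]
  Define $\eps=\eps(b)$ by $\log(b/(4\eps))=8C_b^8$.
  As $h<\eps$, the second inequality yields $\Theta\ge C_b^4$, that is, $\lambda\ge C_b$.
  The first one then gives $\eps/h\le8\Theta\le8\lambda^4$.
\end{proof}

In the rest of the paper, $\eps=\eps(b)$.

\subsection{The slope estimate}
We shall see in \S\ref{subsec.speed} that the derivative of $Y_I^-$ along the curve is $-\int_IJ\Psi\dd x$, where
\begin{equation}\label{eq.Psi}
  \Psi:=\big(z^2\,U(u)U'(u)\big)_x-\frac1b\,z\,U(u)^2 .
\end{equation}
The integral in the next proposition is therefore the squared slope of $Y^-_I$ for the metric in \eqref{eq.tensor}.

\begin{proposition}\label{prp.slope}
  With a constant $C$ that is independent of $b$,
  \[
    \int_Iu^n\Psi^2\dd x\le C(1+D).
  \]
\end{proposition}

\begin{proof}
  We write $U$ for $U(u)$.
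  All integrals below are finite, because $\supp z$ is a compact subset of $\{u>0\}$.
  From \eqref{eq.U} and $|z_x|\le1+u/b$ we get
  \[
    |\Psi|\le C\,\frac{zU^2}u\Big(1+\frac ub\Big)+C\,\frac{z^2U^2}{u^2}|u_x| .
  \]
  Since $n=k+2$, it follows that $\int_Iu^n\Psi^2\dd x\le C(R_1+R_2)$, with
  \[
    R_1:=\int_Iu^kz^2U^4\Big(1+\frac ub\Big)^2\dd x,\qquad R_2:=\int_Iu^{k-2}z^4U^4u_x^2\dd x .
  \]

  On $\{u\le2b\}$, Lemmas \ref{lem.rho} and \ref{lem.flank} bound the integrand of $R_1$ by
  \[
    9\Big(1+\frac\eps u\Big)(zU)\,zU^2\le C\lambda^5\,zU^2 .
  \]
  On $\{u>2b\}$, we have $U\le2u^{-k}$ and $z\le2b^k$.
  There the integrand is at most $Cu^{2-3k}b^{k-2}z\le Cb^{-2k}z$.
  Thus \eqref{eq.z} yields $R_1\le C\lambda^5$.

  To estimate $R_2$, let
  \[
    F(s):=\int_s^\infty r^{k-2}U(r)^4\dd r\le\Big(1+\frac\eps s\Big)^4\int_s^\infty r^{-3k-2}\dd r\le s^{k-1}U(s)^4 .
  \]
  We integrate by parts.
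  There are no boundary terms, since $z$ vanishes near the end points of $I$ and near the zeros of $u$.
  Using $F\ge0$, Lemma \ref{lem.curv} and the Cauchy--Schwarz inequality, we find
  \begin{align*}
    cR_2&\le-\int_Iz^4\,a\,u_x\,F(u)_x\dd x=\int_IF(u)\big(z^4Lu+4z^3z_x\,a\,u_x\big)\dd x\\
    &\le\lambda^2\int_Iu^{-k}z^4U^4\dd x+C(R_1R_2)^{1/2}.
  \end{align*}
  By Lemma \ref{lem.rho}, $u^{-k}z^4U^4\le(zU)^3\,zU^2\le C\lambda^3zU^2$.
  Hence \eqref{eq.z} and Young's inequality give $R_2\le C(\lambda^5+R_1)\le C\lambda^5$.
  Since $\lambda^5\le C(1+D)$, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sct.proof1}

\subsection{The speed of the regularized contact line}\label{subsec.speed}

\begin{proposition}\label{prp.speed}
  Let $I\subset K_0$ be a valley for all $t\in[t',t'']$, and let
  \[
    Z(t):=\{x\in I:W(t,x)\le w(t)+2b\}.
  \]
  Then, with a constant $C_*$ that is independent of $b$, $\mu$, $I$, $t'$ and $t''$,
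  \[
    |Y_I^-(t'')-Y_I^-(t')|\le C_*\int_{t'}^{t''}\big(1+D(t)\big)^{1/2}
    \Big(\int_{Z(t)\cap\{u(t)>0\}}\frac{J^2}{u^n}\dd x\Big)^{1/2}\dd t .
  \]
\end{proposition}

\begin{proof}
  By Lemma \ref{lem.opt}, the continuous function $W-\xi_*$ on $[t',t'']\times I$
  is positive at the zeros of $u$ and at the end points of $I$.
  By compactness, there are $\kappa,h_0>0$ such that the set $\{W\le\xi_*+\kappa\}$ does not meet these end points,
  and $u>h_0$ on it.
  Choose $g\in C^\infty(\R)$ with $g=U^2$ on $[h_0,\infty)$.
  For $|\xi-\xi_*(t)|\le\kappa$, we may replace $U^2$ by $g$ in $S(t,\xi)$.

  For such $\xi$, define $\Psi(t,\xi)$ by \eqref{eq.Psi} with $z=(\xi-W(t,\cdot))_+$.
  By \eqref{eq.norm}, these functions are bounded in $L^2(I)$, uniformly in $t$ and $\xi$.
  For each $t$, they depend continuously on $\xi$ in $L^2(I)$.

  Take a partition of $[t',t'']$ such that $\xi_*$ oscillates by less than $\kappa$ on each cell $[r,r']$.
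  The definition of $Y_I^-$ and Lemma \ref{lem.chain} give
  \[
    Y_I^-(r')-Y_I^-(r)\ge S(r,\xi_*(r))-S(r',\xi_*(r))=-\int_r^{r'}\!\!\int_IJ\,\Psi(t,\xi_*(r))\dd x\dd t .
  \]
  The opposite inequality holds with $\xi_*(r')$ in place of $\xi_*(r)$.
  We sum over the cells and let the mesh size tend to zero.
  By continuity of $\xi_*$ and dominated convergence,
  \[
    Y_I^-(t'')-Y_I^-(t')=-\int_{t'}^{t''}\!\!\int_IJ\,\Psi(t,\xi_*(t))\dd x\dd t .
  \]
  The function $\Psi(t,\xi_*(t))$ is supported in $Z(t)\cap\{u(t)>0\}$.
  The claim follows from the Cauchy--Schwarz inequality in $x$ and Proposition \ref{prp.slope}.
\end{proof}

For the right end of a dry interval we use
\[
  Y_I^+(t):=\inf_{\xi\in\R}\Big(\xi+\frac12\int_I(W-\xi)_+^2\,U(u)^2\dd x\Big).
\]
The reflection $x\mapsto-x$, together with $\mu\mapsto\mass-\mu$, turns $W(t,x)$ into $-W(t,-x)$.
It therefore exchanges $Y^+$ and $-Y^-$.
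So Lemma \ref{lem.opt} and Proposition \ref{prp.speed} have mirror versions for $Y_I^+$.
They apply if $W\le\max_IW-2b$ at both end points of $I$, and then $\max_IW-2b\le Y_I^+\le\max_IW$.
Note also that enlarging $I$ can only decrease $Y_I^-$ and can only increase $Y_I^+$.

\subsection{Dry intervals between two wet regions}\label{subsec.inner}
Let $(\alpha,\beta)$ be a connected component of $\Omega\setminus\supp u(0)$,
and let $\mu$ be the value of $M(0,\cdot)$ on it. We claim that
\begin{equation}\label{eq.claim}
  u(T)=0\quad\text{on }(\alpha,\beta).
\end{equation}
In this subsection we assume $0<\mu<\mass$.
Then there are $p<\alpha$ and $q>\beta$ in $\Omega$ with
\[
  M(t,p)\le\frac\mu2,\qquad M(t,q)\ge\frac{\mass+\mu}2\qquad\text{for all }t\in[0,T].
\]
We take $K_0:=[p,q]$.
The normalization \eqref{eq.norm} multiplies $M$, $\mu$ and $\mass$ by the same factor, so it does not affect these inequalities.
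Define
\[
  A_b(t):=\int_{K_0\cap\{u(t)>0,\ |M(t,\cdot)-\mu|\le\sqrt b\}}\frac{J^2}{u^n}\dd x,\qquad
  r_b(t):=2b+C_*\int_0^t(1+D)^{1/2}A_b^{1/2}\dd s .
\]
For each $t$, there is at most one point with $M(t,x)=\mu$ and $u(t,x)>0$.
By \eqref{D} and dominated convergence, $\int_0^TA_b\dd t\to0$ as $b\downarrow0$. Since $D\in L^1(0,T)$,
\begin{equation}\label{eq.rb}
  \lim_{b\downarrow0}r_b(T)=0 .
\end{equation}

Put $\ell:=(\alpha+\beta)/2$ and $\eta:=(\beta-\alpha)/8$. Let $b$ be so small that
\begin{equation}\label{eq.small}
  r_b(T)\le\eta,\qquad 2(q-p)b\le\sqrt b,\qquad W(t,q)\le\ell\le W(t,p)\quad\text{for all }t.
\end{equation}
In particular, $2b\le\eta$.
By uniform continuity, there is a partition $0=t_0<\dots<t_N=T$ such that
$|W(t,x)-W(t_j,x)|\le\eta$ for all $x\in K_0$ and $t\in[t_j,t_{j+1}]$.

We shall find points $c_j\in(p,q)$ that separate the two contact lines, in the sense that
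\begin{equation}\label{eq.ind}
  W(t_j,c_j)=\ell,\qquad Y^-_{[p,c_j]}(t_j)\le\alpha+r_b(t_j),\qquad Y^+_{[c_j,q]}(t_j)\ge\beta-r_b(t_j).
\end{equation}
Since $W(0,x)=x$ on $[\alpha,\beta]$, the interval $[p,\ell]$ is a valley at time $0$.
By \eqref{eq.Yw} and its mirror version, we can take $c_0:=\ell$.

Assume \eqref{eq.ind} for some $j<N$. Let $I:=[p,c_j]$ and $t\in[t_j,t_{j+1}]$. Then
\[
  w(t)\le w(t_j)+\eta\le Y_I^-(t_j)+\eta\le\alpha+2\eta,\qquad W(t,c_j)\ge\ell-\eta=\alpha+3\eta .
\]
Together with \eqref{eq.small}, this shows that $I$ is a valley at time $t$.
Since $W_x\le1$, we also have $w(t)\ge W(t,c_j)-(q-p)\ge\alpha-(q-p)$.
Hence $|W(t,x)-x|\le2(q-p)$ for $x\in Z(t)$, and so
\begin{equation}\label{eq.Z}
  |M(t,\cdot)-\mu|\le\sqrt b\qquad\text{on }Z(t).
\end{equation}
The mirror statements hold on $[c_j,q]$. Proposition \ref{prp.speed} therefore gives
\begin{equation}\label{eq.step}
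  Y^-_{[p,c_j]}(t_{j+1})\le\alpha+r_b(t_{j+1}),\qquad Y^+_{[c_j,q]}(t_{j+1})\ge\beta-r_b(t_{j+1}).
\end{equation}

It remains to move the separating point back to the level $\ell$ without any loss in \eqref{eq.step}.
All quantities in this paragraph are taken at time $t_{j+1}$.
If $W(c_j)=\ell$, put $c_{j+1}:=c_j$.
If $W(c_j)>\ell$, let $c_{j+1}$ be the largest point in $(p,c_j)$ with $W=\ell$; it exists because $w<\ell$.
Then $W\ge\ell$ on $[c_{j+1},c_j]$.
So the functions $S$ that belong to $[p,c_j]$ and to $[p,c_{j+1}]$ agree for $\xi\le\ell$.
The maximizer for $[p,c_j]$ satisfies $\xi_*<w+2b\le\alpha+3\eta<\ell$.
By concavity, it is also a maximizer for $[p,c_{j+1}]$, and the value of $Y^-$ is unchanged.
The value of $Y^+$ does not decrease, since its interval is enlarged.
The case $W(c_j)<\ell$ is symmetric.
This proves \eqref{eq.ind} for $j+1$.

Now let $x_b$ be a minimum point of $W(T,\cdot)$ on $[p,c_{N-1}]$, and let $y_b$ be a maximum point on $[c_{N-1},q]$.
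By \eqref{eq.Yw}, \eqref{eq.Z}, \eqref{eq.step} and their mirror versions,
\begin{gather*}
  W(T,x_b)\le\alpha+r_b(T),\qquad W(T,y_b)\ge\beta-r_b(T),\\
  |M(T,x_b)-\mu|\le\sqrt b,\qquad|M(T,y_b)-\mu|\le\sqrt b .
\end{gather*}
Since $x_b\le y_b$ and $W_x\le1$, it follows that $y_b-x_b\ge\beta-\alpha-2r_b(T)$.
Along a sequence $b\downarrow0$, we have $x_b\to x_*$ and $y_b\to y_*$.
Then $x_*<y_*$ by \eqref{eq.rb}, and $M(T,x_*)=M(T,y_*)=\mu$.
Thus $u(T)$ vanishes on $[x_*,y_*]$.

For small $b$ in this sequence, $x_b<y_*$. Hence $M(T,x_b)\le\mu$, and so
\[
  x_b\le W(T,x_b)\le\alpha+r_b(T).
\]
This gives $x_*\le\alpha$. In the same way, $y_*\ge\beta$. Claim \eqref{eq.claim} follows.

\subsection{Outer dry intervals and end of the proof}
Assume next that $\mu=\mass$; the case $\mu=0$ follows by reflection.
Choose $p<\alpha$ as before and any $q\in(\alpha,\beta)$.
Put $I:=K_0:=[p,q]$ and $\eta:=(q-\alpha)/4$, and define $r_b$ as above.
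Since $M\le\mu$, we have $W(t,x)\ge x$ everywhere.
Let $b$ be so small that $r_b(T)\le\eta$, $(q-p)b\le\sqrt b$, and $W(t,p)\ge q$ for all $t$.
Then $W\ge\alpha+4\eta$ at both end points of $I$ at all times, so there is no need to move them.

Choose the partition $(t_j)$ as in \S\ref{subsec.inner}.
Since $W(0,\alpha)=\alpha$, we have $Y_I^-(0)\le\alpha+r_b(0)$ by \eqref{eq.Yw}.
If $Y_I^-(t_j)\le\alpha+r_b(t_j)$, then $w\le\alpha+2\eta$ on $[t_j,t_{j+1}]$.
So $I$ is a valley at these times, and $0\le W(t,x)-x\le q-p$ on $Z(t)$, which implies \eqref{eq.Z}.
Proposition \ref{prp.speed} gives $Y_I^-(t_{j+1})\le\alpha+r_b(t_{j+1})$.
By induction, a minimum point $x_b$ of $W(T,\cdot)$ on $I$ satisfies
\[
  x_b\le W(T,x_b)\le\alpha+r_b(T),\qquad M(T,x_b)\ge\mass-\sqrt b .
\]
Letting $b\downarrow0$, we find $M(T,\alpha)=\mass$, which gives \eqref{eq.claim}.

We have shown that $\supp u(T)\subset\supp u(0)$.
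The time-reversed curve is admissible as well, so the opposite inclusion also holds.
Applying this to the restriction of $u$ to $[0,t]$, for each $t\in(0,T]$, proves Theorem \ref{thm.main}. \qed

\section{Proof of Theorem \ref{thm.main2}}\label{sct.proof2}

\subsection{Weak solutions are admissible curves}
Taking $\zeta$ independent of the space variable in \eqref{eq.weak} and using \eqref{eq.class},
we see that the mass of $u(t)$ is constant.
If it is zero, there is nothing to prove.

Let $d=1$. Take $\Omega:=\OO$ and $a\equiv1$.
Put $J:=\mob(u)(u_{xxx}+f)$ on $\{u>0\}$ and $J:=0$ elsewhere.
Conditions \eqref{C} and \eqref{E} follow from \eqref{eq.weak} and \eqref{eq.class};
the bound in \eqref{E} holds for every $t$ by lower semi-continuity.
For compact $K\subset\Omega$, the function $u$ is bounded on $[0,T]\times K$. There, \eqref{M} gives
\[
  \frac{J^2}{u^n}+u^nu_{xxx}^2\le C_K\,\mob(u)\big(u_{xxx}^2+f^2\big)\qquad\text{on }\{u>0\}.
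\]
So \eqref{D} follows from \eqref{eq.finite}, and Theorem \ref{thm.main} applies.

Let $d\ge2$. We regard $u$ as a function of the volume coordinate $x=r^d/d$, where $r$ is the distance to the origin.
Then $\OO'$ corresponds to an open interval $\Omega$, and the Lebesgue measure corresponds to a constant multiple of $\mathrm dx$.
Moreover,
\[
  \partial_r=r^{d-1}\partial_x,\qquad\Delta u=(a\,u_x)_x\quad\text{with }a:=r^{2d-2}.
\]
On $\{u>0\}$, let $J$ be $r^{d-1}$ times the spherical mean of the radial component of $\mob(u)(\nabla\Delta u+f)$.
Put $J:=0$ elsewhere.
Radial test functions in \eqref{eq.weak} give \eqref{C}.
On compact subsets of $\Omega$, the radius $r$ is bounded above and away from zero, and $u$ is bounded.
So \eqref{E} and \eqref{D} follow as for $d=1$.
By Theorem \ref{thm.main}, the support of $u(t)$ in $\OO'$ is independent of $t$.
The support in $\OO$ is its closure. \qed

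\subsection{The limit of vanishing regularization}
\begin{proof}[Proof of Corollary \ref{cor.slip}]
  The masses of the $u_j$ are constant in time and converge.
  Hence the $u_j$ are bounded in $L^\infty(0,T;H^1(\OO))$.
  Let $g_j:=\mob_j(u_j)^{1/2}\partial_x^3u_j$ on $\{u_j>0\}$ and $g_j:=0$ elsewhere.
  Then the $g_j$ and the fluxes $J_j=\mob_j(u_j)^{1/2}g_j$ are bounded in $L^2((0,T)\times\OO)$.
  In particular, $\partial_tu_j$ is bounded in $L^2(0,T;H^{-1}(\OO))$.
  By the Aubin--Lions--Simon lemma \cite{Simon}, every subsequence has a further subsequence along which
  $u_j\to u$ uniformly on $[0,T]\times\OO$ and $g_j\rightharpoonup g$ in $L^2$.

  The limit $u$ has constant mass and satisfies \eqref{E}. It satisfies \eqref{C} with $J:=\mob(u)^{1/2}g$.
  On each compact subset of $\{u>0\}$, the mobilities $\mob_j(u_j)$ converge uniformly to a positive function.
  Therefore $\partial_x^3u_j\rightharpoonup\mob(u)^{-1/2}g$ in $L^2$ there.
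  It follows that $u_{xxx}\in L^2_{\rm loc}(\{u>0\})$ and that $\mob(u)u_{xxx}^2=g^2$ on $\{u>0\}$.
  By \eqref{M}, condition \eqref{D} holds.

  So either $u\equiv0$, or $u$ is $n$-admissible and Theorem \ref{thm.main} applies.
  In both cases $u$ vanishes on $[0,T]\times(\OO\setminus\supp u_0)$.
  Since the initial subsequence was arbitrary, the claim follows.
\end{proof}

\appendix
\section{Appendix}
The following chain rule was used in the proof of Proposition \ref{prp.speed}.

\begin{lemma}\label{lem.chain}
  In the setting of Section \ref{sct.prelims}, let $I\subset K_0$ be a compact interval,
  let $g\in C^\infty(\R)$ and $\xi\in\R$, and put $z:=(\xi-W)_+$.
  Assume that $W(t,\cdot)>\xi$ at both end points of $I$ for all $t\in[r,r']$. Then
  \[
    \frac12\int_Iz^2g(u)\dd x\,\bigg|_{t=r}^{t=r'}
    =\int_r^{r'}\!\!\int_IJ\Big(\frac12\big(z^2g'(u)\big)_x-\frac1b\,z\,g(u)\Big)\dd x\dd t .
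  \]
\end{lemma}

\begin{proof}
  Let $u^\delta$, $W^\delta$ and $J^\delta$ be the mollifications in $x$ at a scale $\delta<\delta_0$,
  and put $z^\delta:=(\xi-W^\delta)_+$.
  By \eqref{C} and \eqref{eq.W}, the functions $u^\delta$ and $W^\delta$ are absolutely continuous in $t$, with
  $u^\delta_t=-J^\delta_x$ and $W^\delta_t=J^\delta/b$ on $I$.
  For small $\delta$, the function $z^\delta$ vanishes at the end points of $I$.
  The formula for the mollified functions thus follows from the usual chain rule and one integration by parts.

  As $\delta\downarrow0$, the functions $u^\delta$, $W^\delta$ and $W^\delta_x$ converge uniformly on $[r,r']\times I$,
  while $u^\delta_x$ and $J^\delta$ converge in $L^2((r,r')\times I)$.
  Since
  \[
    \tfrac12\big(z^2g'(u)\big)_x=-zW_x\,g'(u)+\tfrac12z^2g''(u)\,u_x,
  \]
  and likewise for the mollified functions, both sides pass to the limit.
\end{proof}

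\end{document}
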